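\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\Pb{\mathbb{P}}
\def\Pn{\mathbb{P}^{(n)}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\A{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\bR{\mathbf{R}}
\def\bN{\mathbf{N}}
\def\bT{\mathbf{T}}
\def\bM{\mathbf{M}}
\def\bO{\mathbf{O}}
\def\eps{\varepsilon}
\def\Per{\mathrm{Per}}
\def\Isl{\mathrm{Isl}}
\newcommand{\br}[1]{\langle #1\rangle}
\allowdisplaybreaks

\begin{document}

\title[The boundary of the range of branching L\'evy processes]{On the boundary of the range of critical branching L\'evy processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the boundary of the set of sites visited by a critical branching L\'evy process on $\Z^d$ conditioned to produce at least $n$ particles. The offspring law is attracted to a stable or Gaussian law, and the jumps have either finite range or a stable tail. In an explicit window of dimensions, we prove that the perimeter and the numbers of occurrences of all local boundary configurations, divided by one explicit power of $n$, converge jointly to multiples of a single positive random variable. For simple random walk with binary branching, the power is $1-1/\sqrt2$ in $\Z^2$ and $(9-\sqrt{17})/8$ in $\Z^3$. For long-range jumps, this establishes the anomalous growth of the number of clusters predicted by Cao, Le Doussal and Rosso. In dimension one we also obtain the tail exponent which they conjectured for the cluster lengths.
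\end{abstract}

\maketitle

\section{Statement of the main results}

\subsection{Introduction}
Let $X$ be a branching L\'evy process on $\Z^d$. Its particles move independently like a compound Poisson process $L$, which jumps at rate 1 with step distribution $\theta$. After an exponential lifetime of mean 1, a particle is replaced on the spot by $k$ children with probability $p_k$. We write $\Pb_z$ for the law of $X$, or of $L$, started from $z$, and $\Pb=\Pb_0$. We take $\sum kp_k=1$ and $p_1\ne1$, so that the total number $\bN$ of particles and the set $\bR$ of visited sites are finite.

The study of $\bR$ goes back to Sawyer and Fleischman \cite{SF}, for whom it was the territory of a mutant allele. On the line, most of the attention has gone to $\bM=\max\bR$. When the offspring law is attracted to a $\beta$-stable law, $\Pb(\bM\ge x)$ is of order $x^{-2/(\beta-1)}$ for centered light-tailed motions \cite{SF,LS1,HJRS}, and of order $x^{-\alpha/\beta}$ for motions with tail index $\alpha<2$, see \cite{LS2} and Profeta \cite{Pro}. For simple random walk on $\Z$, the maximum and the minimum make up the whole boundary of $\bR$. When $d\geq2$, or when long jumps break the territory into pieces, the extreme points say little about its boundary.

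The volume of $\bR$ is studied in \cite{LGL,Zhu,Aur}. Two lines of work concern the boundary. For super-Brownian motion with quadratic branching, Mytnik and Perkins \cite{MP} and Hong, Mytnik and Perkins \cite{HMP} showed that it has dimension $4-2\sqrt2$ if $d=2$ and $(9-\sqrt{17})/2$ if $d=3$, and Hong \cite{Hong} constructed a natural measure on it. The underlying exponents appear in Abraham and Werner \cite{AW}; see also Le Gall \cite{LG} for a related avoidance problem on the lattice. The continuum results do not give the size of the lattice boundary, which is not a continuous functional of the rescaled process.

For long-range jumps, binary branching and $d\in\{1,2\}$, Cao, Le Doussal and Rosso \cite{CLR} predicted by a non-rigorous asymptotic analysis that the mean number of clusters grows with a new exponent $\chi$. They also conjectured that for $d=1$ the cluster lengths have a density of order $m^{-\chi-1}$.

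We prove a limit theorem for the lattice boundary which covers both situations and allows stable branching.

\begin{assumption}
Either $\beta=2$ and $(p_k)$ has a moment of order larger than $2$, or $\beta\in(1,2)$ and $\sum_{k\ge n}p_k=c_\beta n^{-\beta}(1+O(n^{-\eta}))$ with $c_\beta,\eta>0$. The law $\theta$ is symmetric and, with $\gamma=\alpha/(\beta-1)$, one of the following holds.
\begin{enumerate}
\item[(LR)] $\alpha\in(0,2)$, $\theta(y)=c_\theta|y|^{-d-\alpha}(1+O(|y|^{-\eta}))$ with $c_\theta,\eta>0$, and $\gamma<d<\gamma+\alpha$.
\item[(SR)] $\alpha=2$, $\theta$ has a finite support which generates $\Z^d$, its covariance matrix is scalar, and $2\le d<\gamma+2$.
\end{enumerate}
\end{assumption}

Define
\[
\Lambda(s)=-c_L\frac{\Gamma(\frac{s+\alpha}2)\Gamma(\frac{d-s}2)}{\Gamma(\frac s2)\Gamma(\frac{d-s-\alpha}2)}\quad(0<s<d)\ \text{ under (LR)},\qquad
\Lambda(s)=c_L\,s(s+2-d)\ \text{ under (SR)}.
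\]
The constant $c_L>0$ is fixed in Lemma \ref{lem:pow} and plays no role for the moment. Let $q$ be the unique solution of
\begin{equation}\label{eq:q}
\Lambda(q)=\beta\Lambda(\gamma),\quad q>\gamma,\qquad\text{and set}\qquad \delta=q-\gamma,\qquad \chi=d-\delta .
\end{equation}
Then $\gamma<\chi<d$ under (LR) and $d-1<\chi<d$ under (SR).

A \emph{boundary observable} is a real function $\varphi$ of a set $S\subset\Z^d$ which depends only on $S\cap G$ for some finite set $G$, and which vanishes when $S\cap G=\emptyset$ and when $S\cap G=G$.

\begin{theorem}\label{theo:1}
For every boundary observable $\varphi$, the limit
\[
\kappa(\varphi)=\lim_{|z|\to\infty}|z|^q\,\E_z[\varphi(\bR)]
\]
exists and is finite. It is positive if $\varphi\ge0$ and $\E_z[\varphi(\bR)]>0$ for all but finitely many $z$.
\end{theorem}

Let $S_\varphi=\sum_x\varphi(\bR-x)$. Let $\Per$ be the number of nearest-neighbor edges with exactly one end in $\bR$, and let $\Isl$ be the number of \emph{islands}, that is, of nearest-neighbor connected components of $\bR$. Throughout the paper,
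\[
\Pn=\Pb(\,\cdot\mid\bN\ge n),\qquad r=n^{1/(\gamma+\alpha)} .
\]
The length $r$ is the typical displacement of a particle under $\Pn$. Our main result is the following.

\begin{theorem}\label{theo:2}
There is a random variable $Z$, with $0<Z<\infty$ a.s., such that under $\Pn$, for any boundary observables $\varphi_1,\dots,\varphi_k$,
\[
n^{-\frac{\chi}{\gamma+\alpha}}\big(\Per,\ \Isl,\ S_{\varphi_1},\dots,S_{\varphi_k}\big)
\xrightarrow[n\to\infty]{\text{law}}
\big(\kappa_{\Per},\ \kappa_{\Isl},\ \kappa(\varphi_1),\dots,\kappa(\varphi_k)\big)\,Z .
\]
The constants $\kappa_\Per$ and $\kappa_\Isl$ are finite, $\kappa_\Per>0$, and $\kappa_\Isl>0$ under {\rm(LR)}. Up to a constant factor, the law of $Z$ depends only on $(d,\alpha,\beta)$.
\end{theorem}

In particular, the relative frequencies of local configurations along the boundary converge to deterministic limits. For $\alpha=\beta=2$, Equation \eqref{eq:q} gives $q=2\sqrt2$ if $d=2$ and $q=(1+\sqrt{17})/2$ if $d=3$. The perimeter is then of order $n^{1-1/\sqrt2}$ and $n^{(9-\sqrt{17})/8}$ respectively, and $\chi$ is the dimension found in \cite{MP}.

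\begin{theorem}\label{theo:3}
Assume {\rm(LR)} with $d=1$. Under $\Pn$, the proportion of islands having at least $m$ sites converges in probability to a number $Q(m)$, and there are $c,C>0$ such that
\[
c\,m^{-\chi}\le Q(m)\le C\,m^{-\chi}\qquad\text{for all }m\ge1 .
\]
\end{theorem}

This is the one-dimensional conjecture of \cite{CLR} at the level of the tail. We do not prove its local form, nor the corresponding conjecture for cluster areas in the plane.

\subsection{Comments on the hypotheses}
The function $\Lambda$ is convex, as Lemma \ref{lem:pow} shows. It satisfies $\Lambda(0^+)=0$, and $\Lambda(\gamma)>0$ because $d<\gamma+\alpha$. It tends to $+\infty$ at the right end of its domain. So $q$ is well defined, and $\Lambda(s)-\Lambda(q)$ has the sign of $s-q$. Under (LR) we have $q<d$. Under (SR) we have $\Lambda(\gamma+1)-\beta\Lambda(\gamma)=c_L(d-1)>0$, hence $\delta<1$. For $\beta=2$, the window in (LR) reads $d/2<\alpha<d$, which is the whole region where \cite{CLR} predicts a new exponent.

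Below, $c$, $C$ and $\eta$ are positive constants which may change from line to line, and $B_R=\{z\in\Z^d:|z|\le R\}$. We often use $\beta\gamma=\gamma+\alpha$. Let
\[
F(t)=\sum_kp_k(1-t)^k-1+t,\qquad t\in[0,1].
\]
This function is increasing and convex, and $F''$ is non-increasing. Summation by parts and the monotone density theorem give, for some $c_F>0$,
\begin{equation}\label{eq:F}
F'(t)=\beta c_Ft^{\beta-1}(1+O(t^\eta)),\qquad F''(t)\sim\beta(\beta-1)c_Ft^{\beta-2}\qquad(t\downarrow0).
\end{equation}

We use the following classical facts. The process $L$ satisfies the functional and local limit theorems, with normalization $t^{1/\alpha}$ and an isotropic $\alpha$-stable limit. We have $\Pb(\bN\ge n)\sim c\,n^{-1/\beta}=c\,r^{-\gamma}$, so that
\begin{equation}\label{eq:cost}
\Pn\le Cr^\gamma\,\Pb .
\end{equation}
Under $\Pn$, the height process of the genealogical tree, rescaled by $n$ in time and by $n^{1-1/\beta}=r^\alpha$ in height, converges jointly with $\bN/n$. The limit is a multiple of the excursion of the $\beta$-stable height process conditioned to have length at least 1, together with that length; see \cite[Sections 2.3 and 2.5]{DLG} and \cite{Kor}. Since the survival probability solves $y'=-F(y)$, the extinction time divided by $r^\alpha$ is tight in $(0,\infty)$ under $\Pn$.

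Let $\bO(x)$ be the total time spent at $x$ by all the particles, and let $\bT=\sum_x\bO(x)$. Under $\Pn$,
\begin{equation}\label{eq:mu}
\mu_n:=\frac1n\sum_x\bO(x)\,\delta_{x/r}\xrightarrow[n\to\infty]{\text{law}}\mu
\end{equation}
for the weak topology. Indeed, the rescaled tree distances between the root and $k$ uniformly chosen particles converge. Given the tree, the displacements made during the different lifetimes are i.i.d., so the rescaled birth places of these $k$ particles converge as well. As $k$ is arbitrary, the empirical measure of the birth places converges. Weighting by the lifetimes and adding the motion within a lifetime does not change the limit.

The mass of $\mu$ is the common limit of $\bN/n$ and $\bT/n$, and lies in $(1,\infty)$. Every non-empty open set is charged by $\mu$ with positive probability. Up to a dilation, the law of $\mu$ depends only on $(d,\alpha,\beta)$.

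\subsection{A non-linear equation}
Let $\A f(z)=\sum_y\theta(y)(f(z+y)-f(z))$. For a potential $U:\Z^d\to[0,\infty]$, set
\[
\br U=\sum_xU(x)\bO(x),\qquad u_U(z)=\E_z\big[1-e^{-\br U}\big],\qquad U_x=U(\cdot-x),
\]
with $0\cdot\infty=0$. If $U=\infty\cdot1_A$, then $u_U$ is the probability of visiting $A$, which we also denote by $u_A$. Note that $u_U\vee u_V\le u_{U+V}\le u_U+u_V$.

\begin{lemma}\label{lem:eq}
At every site where $U$ is finite,
\begin{equation}\label{eq:key}
\A u_U=F(u_U)-U(1-u_U).
\end{equation}
Moreover, let $f$ be bounded with $\limsup_{|z|\to\infty}f(z)\le0$. If $\A f>0$ wherever $f>0$, then $f\le0$.
\end{lemma}

\begin{proof}
Conditioning on the first jump or death shows that $v=1-u_U$ satisfies
\[
(2+U(z))v(z)=\sum_y\theta(y)v(z+y)+\sum_kp_kv(z)^k,
\]
which is \eqref{eq:key}. For the second claim, a positive supremum of $f$ would be attained, at a point where $\A f\le0$.
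\end{proof}

We call the second claim the maximum principle. It applies in particular if $(\A-k)f\ge0$ with $k>0$ on some set, and $f\le0$ outside that set. Our comparison functions are, for $\ell\ge1$,
\[
h_{s,\ell}(z)=(\ell\vee|z|)^{-s},\qquad h^0_{s,\ell}(z)=|z|^{-s}1_{\{|z|>\ell\}} .
\]

\begin{lemma}\label{lem:pow}
Fix $s_0>0$, with $s_0<d$ under {\rm(LR)}. For a suitable $c_L$, there are $\eta,K>0$ such that for $0<s\le s_0$, $|z|\ge K\ell$ and $h\in\{h_{s,\ell},h^0_{s,\ell}\}$,
\[
\A h(z)=|z|^{-s-\alpha}\big(\Lambda(s)+O((\ell/|z|)^\eta)\big).
\]
For such $z$ and any function $f$,
\begin{equation}\label{eq:cut}
|\A(f1_{B_\ell})(z)|\le C|z|^{-d-\alpha}\sum_{B_\ell}|f|\ \text{ under {\rm(LR)}},\qquad \A(f1_{B_\ell})(z)=0\ \text{ under {\rm(SR)}}.
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{eq:cut} is immediate, and under (SR) the first claim is Taylor's formula. Under (LR), the classical formula for the fractional Laplacian of a power gives, for the right $c_L$,
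\[
c_\theta\ \mathrm{p.v.}\!\int_{\R^d}\big(|z+y|^{-s}-|z|^{-s}\big)|y|^{-d-\alpha}dy=\Lambda(s)|z|^{-s-\alpha}.
\]
In particular $\Lambda$ is convex. Let $\ell/|z|\le\eps\le1/4$. In this integral and in the sum $\A h(z)$, the region $|y|\le\eps|z|$ contributes $O(\eps^{2-\alpha})|z|^{-s-\alpha}$, by symmetry and Taylor's formula. The region $|z+y|\le\eps|z|$ contributes $O(\eps^{d-s})|z|^{-s-\alpha}$. On the rest, the sum and the integral differ by $O(\eps^{-C}|z|^{-\eta})|z|^{-s-\alpha}$. It remains to take for $\eps$ a small power of $\ell/|z|$.
\end{proof}

\begin{remark}
Here is the heuristic behind \eqref{eq:q}. Define $\omega>0$ by $c_F\omega^{\beta-1}=\Lambda(\gamma)$. Then $\omega|z|^{-\gamma}$ almost solves $\A u=F(u)$; compare \cite{CV}. Hitting probabilities of finite sets all share this leading term. The difference of two of them therefore solves a linear equation with potential $F'(\omega|z|^{-\gamma})\approx\Lambda(q)|z|^{-\alpha}$, whose decaying solution is $|z|^{-q}$. Summing over $r^d$ sites and dividing by $\Pb(\bN\ge n)$ gives $r^\chi$.

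This linearization is the source of the exponents in \cite{AW,MP,CLR}. We also borrow from \cite{Hong} the idea of comparing two approximations of the boundary in $L^2$, and from \cite{HMP} the use of exit measures to upgrade positive probability to probability one. The estimates which those works draw from Bessel processes are replaced here by the maximum principle.
\end{remark}

\section{Proof of Theorem \ref{theo:1}}

\subsection{First bounds}
Consider functions $f:\Z^d\to[0,1]$, each attached to a scale $\ell\ge1$. We say that $f$ is
\begin{itemize}
\item \emph{$\ell$-bounded} if it vanishes at infinity, $f\le C\ell^{-\gamma}$ outside $B_\ell$, and $\sum_{B_\ell}f\le C\ell^{d-\gamma}$;
\item \emph{$\ell$-positive} if for every $K$ we have $f\ge c_K\ell^{-\gamma}$ on $B_{K\ell}\setminus B_\ell$, with $c_K>0$.
\end{itemize}
In the next two lemmas, the inequalities in the hypotheses and in the conclusions are meant outside $B_\ell$. The constants in the conclusions depend on those in the hypotheses, but not on $\ell$.

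\begin{lemma}\label{lem:nonlin}
\begin{enumerate}
\item If $u$ is $\ell$-positive and $\A u\le F(u)$, then $u(z)\ge\omega|z|^{-\gamma}(1-C(\ell/|z|)^\eta)$.
\item If $u$ is $\ell$-bounded and $\A u\ge F(u)$, then $u(z)\le\omega|z|^{-\gamma}(1+C(\ell/|z|)^\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $h=h^0_{\gamma,\ell}$. By Lemma \ref{lem:pow}, $\A h\ge\frac12\Lambda(\gamma)h^\beta$ outside $B_{K\ell}$ if $K$ is large. In case (1), take $\eps\in(0,\omega)$ so small that $\A(\eps h)\ge F(\eps h)$ there and $\eps h\le u$ on $B_{K\ell}$. The maximum principle gives $u\ge\eps h$. In case (2), take any $\eps\in(0,\omega)$.

By convexity, at a point where $u\ge\eps h$, the slope of $F$ between $u$ and $\omega h$ is at least its slope between $\eps h$ and $\omega h$. Since $(\omega^\beta-\eps^\beta)/(\omega-\eps)>\omega^{\beta-1}$, the latter is at least $(\Lambda(\gamma)+2c)|z|^{-\alpha}$ for large $|z|$. Choose $\eta$ small and then $K$ large, so that outside $B_{K\ell}$ this bound holds and
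\[
\A h_{\gamma+\eta,\ell}\le(\Lambda(\gamma)+c)|z|^{-\gamma-\eta-\alpha},\qquad
|\A(\omega h)-F(\omega h)|\le C_0\ell^\eta|z|^{-\gamma-\eta-\alpha}.
\]
In case (2), $|\A(u1_{B_\ell})|$ obeys the second bound too, by \eqref{eq:cut}. Now set
\[
f=\omega h-u-C\ell^\eta h_{\gamma+\eta,\ell}\ \text{ in case (1)},\qquad
f=u1_{B_\ell^c}-\omega h-C\ell^\eta h_{\gamma+\eta,\ell}\ \text{ in case (2)}.
\]
For $C$ large, $f\le0$ on $B_{K\ell}$. Wherever $f>0$ we have $u\ge\eps h$, and therefore
\[
\A f\ge(cC-2C_0)\ell^\eta|z|^{-\gamma-\eta-\alpha}>0.
\]
Hence $f\le0$.
\end{proof}

\begin{lemma}\label{lem:lin}
Let $k_\pm(z)=\Lambda(q)|z|^{-\alpha}(1\pm C(\ell/|z|)^{2\eta})$.
\begin{enumerate}
\item If $w$ is $\ell$-bounded and $\A w\ge k_-w$, then $w(z)\le C\ell^\delta|z|^{-q}$.
\item If $w$ is $\ell$-positive and $\A w\le k_+w$, then $w(z)\ge c\,\ell^\delta|z|^{-q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
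Decrease $\eta$ so that the error in Lemma \ref{lem:pow} has exponent $2\eta$ for $s\le q+\eta$, and so that $q+2\eta<d$ under (LR). Put
\[
\Psi_\ell=h_{q,\ell}-\tfrac12\ell^\eta h_{q+\eta,\ell},\qquad \Psi^0_\ell=h^0_{q,\ell}+\ell^\eta h^0_{q+\eta,\ell}.
\]
These functions are comparable to $h_{q,\ell}$ and $h^0_{q,\ell}$. Since $\Lambda(q+\eta)>\Lambda(q)$, there is $K_0$ such that for $|z|>K_0\ell$ we have $k_->0$ and
\begin{equation}\label{eq:barrier}
(\A-k_-)\Psi_\ell\le-c\,\ell^\eta|z|^{-q-\eta-\alpha},\qquad(\A-k_+)\Psi^0_\ell\ge0 .
\end{equation}
For (1), apply the maximum principle to $w1_{B_\ell^c}-C\ell^\delta\Psi_\ell$ with $C$ large. This function is non-positive on $B_{K_0\ell}$, and \eqref{eq:barrier} absorbs the error \eqref{eq:cut}. For (2), apply it to $c\,\ell^\delta\Psi^0_\ell-w$ with $c$ small.
\end{proof}

\subsection{Hard and soft patterns}
A \emph{pattern} is a triple $\pi=(V,V',\ell)$, where $V\le V'$ are potentials supported in $B_\ell$, of one of two kinds.
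\begin{itemize}
\item \emph{Hard}: $V=\infty\cdot1_A$ and $V'=\infty\cdot1_G$, with $\emptyset\neq A\subset G$. Each argument involves only finitely many hard patterns, fixed in advance.
\item \emph{Soft}: $V(z)=\ell^{-\gamma-\alpha}(1-|z|/\ell)_+$ and $V'=2V$, with $\ell\ge1$ arbitrary.
\end{itemize}
We set
\[
Y_\pi(x)=\ell^{-\delta}\big(e^{-\br{V_x}}-e^{-\br{V'_x}}\big)\ge0,\qquad
w_\pi(z)=\E_z[Y_\pi(0)]=\ell^{-\delta}\big(u_{V'}(z)-u_V(z)\big).
\]
A boundary observable can be written $\varphi(S)=\sum_{A\subset G}c_A1_{\{S\cap A=\emptyset\}}$, and its two vanishing conditions read $c_\emptyset=0$ and $\sum c_A=0$. Therefore $\varphi(\bR-x)$ is a fixed linear combination of variables $Y_\pi(x)$ with $\pi$ hard. Soft patterns will link these variables to the measure $\mu$.

For the constant potential $1/n$, with $n\geq1$ real, \eqref{eq:key} reads $F(u)=(1-u)/n$. Hence
\begin{equation}\label{eq:const}
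c\,r^{-\gamma}\le u_{1/n}=\E\big[1-e^{-\bT/n}\big]\le Cr^{-\gamma}.
\end{equation}
It follows that $u_{V'}\le C\ell^{-\gamma}$ everywhere, for all patterns. Next, for soft patterns,
\begin{equation}\label{eq:soft}
\ell^qw_\pi(z)\text{ has a limit in }(0,\infty)\text{ when }\ell\to\infty\text{ and }z/\ell\text{ converges in }\R^d.
\end{equation}
Indeed, the event $\{\bN<\eps\ell^{\gamma+\alpha}\}$ contributes at most $\ell^{-\alpha}\E[\bN;\bN<\eps\ell^{\gamma+\alpha}]\le C\eps^{1-1/\beta}$. The contribution of its complement has a positive limit by \eqref{eq:mu}.

So $u_V$ and $u_{V'}$ are $\ell$-bounded and $\ell$-positive, uniformly in $\pi$; for bounded $\ell$ this follows from irreducibility. By Lemma \ref{lem:nonlin} and \eqref{eq:F}, outside $B_\ell$,
\begin{equation}\label{eq:uk}
u_V,\,u_{V'}=\omega|z|^{-\gamma}\big(1+O((\ell/|z|)^{\eta})\big),\qquad
\A w_\pi=k_\pi w_\pi,\qquad k_-\le k_\pi\le k_+,
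\end{equation}
where $k_\pi$ is the slope of $F$ between $u_V$ and $u_{V'}$. With Lemma \ref{lem:lin}, we get on the whole of $\Z^d$
\begin{equation}\label{eq:wup}
u_{V'}\le Ch_{\gamma,\ell},\qquad w_\pi\le Ch_{q,\ell}.
\end{equation}

\subsection{The asymptotics}

\begin{lemma}\label{lem:ratio}
For each pattern there is $\kappa_\pi\in[0,C]$ such that $|z|^qw_\pi(z)-\kappa_\pi\to0$ as $|z|/\ell\to\infty$, uniformly in $\pi$. For soft patterns, $\kappa_\pi$ tends to a limit $\kappa_*>0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Let $f(z)=|z|^qw_\pi(z)$, which is bounded by \eqref{eq:wup}.

\smallskip
\emph{Step 1.} For $K$ large, $R\ge K\ell$ and $|z|\ge R$, we claim that
\begin{equation}\label{eq:weak}
\min_{B_R\setminus B_{R/K}}f-CK^{-\eta}\le f(z)\le\max_{B_R\setminus B_{R/K}}f+CK^{-\eta}.
\end{equation}
Let $m$ be the maximum on the right, and let $v=(w_\pi-m|z|^{-q})1_{\{|z|>R/K\}}$. Then $v\le0$ on $B_R$. Outside $B_R$, Lemma \ref{lem:pow}, \eqref{eq:uk} and \eqref{eq:wup} give
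\[
|(\A-k_\pi)v|\le C(R/K)^\eta|z|^{-q-\eta-\alpha},
\]
where we used $q<d$ under (LR). By \eqref{eq:barrier} at the scale $R/K_0\ge\ell$, the maximum principle yields $v\le CK^{-\eta}\Psi_{R/K_0}$. The lower bound is symmetric.

\smallskip
\emph{Step 2.} Let $R=R_j\to\infty$ and $\cC_K=B_{KR}\setminus B_{R/K}$. Let $v_j$ be functions with $|v_j|\le CR^qh_{q,1}$ such that, uniformly on each $\cC_K$,
\[
v_j\ge-o(1),\qquad \A v_j=\Lambda(q)|z|^{-\alpha}v_j+o(R^{-\alpha}).
\]
We claim that if $v_j(y_j)\to0$ for some points with $|y_j|=R$, then $v_j\to0$ uniformly on each $\cC_K$.

Fix $K$ and let $\tau$ be the exit time of $L$ from $\cC_{4K}$. Under (LR), before $\tau$ the walk jumps to a given site of $B_{R/(8K)}$ at rate $O(R^{-d-\alpha})$. So for $K'\ge8K$,
\begin{equation}\label{eq:ui}
\E_z\big[|v_j(L_\tau)|;\ \tau\le t,\ |L_\tau|\le R/K'\big]\le C_K\,tR^{-\alpha}(K')^{q-d}.
\end{equation}
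Under (SR) this expectation vanishes. For $z\in\cC_{2K}$ and $t=\eps R^\alpha$ we have $\Pb_z(\tau\le t)=O(\eps)$, and Dynkin's formula gives
\[
v_j(z)=\E_z[(v_j1_{\cC_{4K}})(L_t)]+O(\eps).
\]
By the local limit theorem, the laws of $L_t$ started from $z$ and $z'$ are $\eps$-close in total variation if $|z-z'|\le c(\eps)R$ and $j$ is large.

Suppose that $v_j(z_j)\ge c>0$ along a subsequence, with $z_j\in\cC_K$. By the above, $v_j\ge c/2$ on a ball of radius $c'R$ around $z_j$. With $t=R^\alpha$, the Feynman--Kac formula gives
\[
v_j(y_j)=\E_{y_j}\Big[e^{-\Lambda(q)\int_0^{t\wedge\tau}|L_s|^{-\alpha}ds}\,v_j(L_{t\wedge\tau})\Big]+o(1).
\]
The negative part of $v_j$ contributes $o(1)$, by \eqref{eq:ui} and because $|v_j|\le C(K')^{-q}$ outside $B_{K'R}$. The probability that $\tau>t$ and that $L_t$ lies in the ball is bounded below by the functional limit theorem: under (SR) the annulus is connected, and under (LR) the limit process can jump into the ball. Hence $\liminf v_j(y_j)>0$ along the subsequence, a contradiction.

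\smallskip
\emph{Step 3.} Take any patterns $\pi_j$, and points $z_j,z_j'$ with $(|z_j|\wedge|z'_j|)/\ell_j\to\infty$. To prove the first claim, it suffices to show that $f_j(z_j)-f_j(z_j')\to0$ along a subsequence.

Let $M_j(R)=\sup_{|z|\ge R}f_j(z)$. After extraction, $m=\lim_K\lim_jM_j(K\ell_j)$ exists, with $K$ running over the integers. Choose $R_j'\le|z_j|\wedge|z_j'|$ such that $R'_j/\ell_j\to\infty$ and $M_j(R_j')\to m$. By \eqref{eq:weak} with $K=(R_j'/\ell_j)^{1/2}$, there are points $y_j\in B_{R'_j}$ with $|y_j|/\ell_j\to\infty$ and $f_j(y_j)\to m$.

Step 2 applies with $R=|y_j|$ and $v_j=R^q(mh_{q,1}-w_{\pi_j})$. It shows that $f_j\to m$ uniformly on each $\cC_K$. Then \eqref{eq:weak} implies that $f_j(z_j)$ and $f_j(z_j')$ both tend to $m$.

Finally, for soft patterns, this uniform convergence and \eqref{eq:soft} show that $\kappa_\pi$ converges as $\ell\to\infty$. By \eqref{eq:soft} again, $\ell^\delta w_\pi$ is $\ell$-positive, so the limit is positive by Lemma \ref{lem:lin}.
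\end{proof}

The existence of $\kappa(\varphi)$ follows by linearity. Now let $\varphi\ge0$ and $w(z)=\E_z[\varphi(\bR)]$. For $z\notin G$, condition on the first jump or death. In the case of a death, keep only the event that exactly one child has a progeny visiting $G$, which contributes $(1-F'(u_G))w$. This gives
\begin{equation}\label{eq:super}
\A w\le F'(u_G)\,w\qquad\text{outside }G.
\end{equation}
If $w>0$ outside a finite set, then $w$ is $\ell$-positive for some fixed $\ell$. So $\kappa(\varphi)>0$ by \eqref{eq:uk} and Lemma \ref{lem:lin}, and Theorem \ref{theo:1} is proved.\qed

\section{Proof of Theorem \ref{theo:2}}

We shall show that $r^{-\chi}\sum_xY_\pi(x)$ depends asymptotically on $\pi$ only through the factor $\kappa_\pi$, as long as $\ell=o(r)$.

\subsection{Moment bounds}
For two patterns $\pi=(V,V',\ell)$, $\tilde\pi=(U,U',\tilde\ell)$ and two sites $x,y$, set $u=u_{V_x+U_y}$ and
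\[
a(z)=\E_z\big[Y_\pi(x)e^{-\br{U_y}}\big],\qquad b(z)=\E_z\big[e^{-\br{V_x}}Y_{\tilde\pi}(y)\big],\qquad W(z)=\E_z\big[Y_\pi(x)Y_{\tilde\pi}(y)\big].
\]
Let $u^+=u+\ell^\delta a+\tilde\ell^\delta b$. Then
\[
u_{V'_x+U_y}=u+\ell^\delta a,\qquad u_{V_x+U'_y}=u+\tilde\ell^\delta b,\qquad u_{V'_x+U'_y}=u^+-(\ell\tilde\ell)^\delta W .
\]
Wherever the potentials vanish and $u^+\le1$, Equation \eqref{eq:key} and the mean value theorem give
\begin{equation}\label{eq:abW}
\A a=F'(\cdot)\,a,\qquad \A b=F'(\cdot)\,b,\qquad \A W=F'(\cdot)\,W-F''(\cdot)\,ab,
\end{equation}
where each dot stands for some number in $[u,u^+]$. We write $t=t(z)=|z-x|\wedge|z-y|$.

\begin{lemma}\label{lem:mom}
The following bounds hold uniformly over the patterns.
\begin{enumerate}
\item Let $D\ge1$, and let $U$ be any potential with $U\le D^{-\gamma-\alpha}$ and $u_U\le CD^{-\gamma}$ on $B_D$. Then
\[
\E_z\big[Y_\pi(0)(1-e^{-\br U})\big]\le CD^{-\gamma}h_{\delta,\ell}(z).
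\]
\item If $R\ge C\ell$, then $\sum_{|x|>R}\E\big[Y_\pi(x)e^{-\bT/n}\big]\le Cr^\alpha R^{d-q-\alpha}$. Under {\rm(LR)}, we also have $\E[\#\bR\,e^{-\bT/n}]\le Cr^{d-\gamma}$.
\item Let $s\in[\delta,q)$ and $D=|x-y|\vee\ell$. If $\ell=\tilde\ell$, or if $D/(\ell\vee\tilde\ell)$ is large enough, then
\[
W(z)\le CD^{s-q-\delta}\big(h_{s,\ell}(z-x)+h_{s,\tilde\ell}(z-y)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v$ be the left-hand side and let $\hat w=w_\pi-v=\ell^{-\delta}(u_{V'+U}-u_{V+U})$. Fix $K$ large. The bound holds outside $B_D$ because $v\le w_\pi$. It holds on $B_{K\ell}\cap B_D$ because $v\le\ell^{-\delta}u_U$.

On $B_D\setminus B_{K\ell}$ we have $\A\hat w=(\hat k+U)\hat w$, where $\hat k$ is the slope of $F$ between $u_{V+U}$ and $u_{V'+U}$. As $F''$ is non-increasing,
\[
\hat k-k_\pi\le u_UF''(u_V)\le CD^{-\gamma}|z|^{\gamma-\alpha}.
\]
The potential $U$ obeys the same bound since $\gamma\ge\alpha$. Therefore, on this set,
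\[
(\A-k_\pi)v=-(\hat k-k_\pi+U)\hat w\ge-CD^{-\gamma}|z|^{-\delta-\alpha},\qquad(\A-k_\pi)h_{\delta,\ell}\le-c|z|^{-\delta-\alpha},
\]
the last inequality because $\Lambda(\delta)<\Lambda(q)$. We conclude by the maximum principle.

(2) Take $U=1/n$ in the definition of $\hat w$. This function is summable, because $\sum_xY_\pi(x)\le C_\ell\,\#\bR$ and $\E[\#\bR\mid\bT]\le1+\bT$. By \eqref{eq:const},
\[
\A\hat w\ge F'(u_{1/n})\hat w\ge c\,r^{-\alpha}\hat w\qquad\text{outside }B_\ell.
\]
Let $\zeta$ be a smooth function of $z/R$ with values in $[0,1]$, equal to $0$ on $B_{R/2}$ and to $1$ outside $B_R$. Then $\A\zeta\le CR^{-\alpha}1_{B_R}$, and $\A\zeta=0$ on $B_{R/4}$ under (SR). By the symmetry of $\theta$ and \eqref{eq:wup},
\[
c\,r^{-\alpha}\sum\zeta\hat w\le\sum\zeta\,\A\hat w=\sum\hat w\,\A\zeta\le CR^{d-q-\alpha}.
\]
For the last claim, repeat this with $V=0$, $V'=\infty\cdot1_{\{0\}}$, $\ell=1$ and $R=r$, using $\hat w\le Ch_{\gamma,1}$ and $\gamma<d$.

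(3) Fix $K$ large. If $\ell=\tilde\ell$ and $D\le2K\ell$, the claim follows from $W(z)\le\ell^{-\delta}w_\pi(z-x)$. So let $D\ge2K(\ell\vee\tilde\ell)$, and call $\Psi$ the sum in the parentheses. If $|z-x|\le K\ell$, then
\[
W(z)\le\ell^{-\delta}w_{\tilde\pi}(z-y)\le C\ell^{-\delta}D^{-q}\le CD^{s-q-\delta}\Psi(z),
\]
because $s\ge\delta$. The case $|z-y|\le K\tilde\ell$ is symmetric.

At the other sites, $u^+\le1$ and $u\ge\omega t^{-\gamma}(1-CK^{-\eta})$ by \eqref{eq:uk}. As $\Lambda(s)<\Lambda(q)$, this gives $(\A-F'(u))\Psi\le-c\,t^{-s-\alpha}$. On the other hand, by \eqref{eq:abW} and \eqref{eq:wup},
\[
(\A-F'(u))W\ge-F''(u)ab\ge-Ct^{\gamma-\alpha}\,t^{-q}(D+t)^{-q}\ge-CD^{s-q-\delta}t^{-s-\alpha}.
\]
The maximum principle ends the proof.
\end{proof}

From now on, $\cC_K=B_{Kr}\setminus B_{r/K}$. Point (3) with $s>q-\chi$ gives, for $r$ large and $0<\eps\le2K$,
\begin{equation}\label{eq:diag}
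\sum_{x,y\in\cC_K,\ |x-y|\le\eps r}\E[Y_\pi(x)Y_\pi(y)]\le C_K\,\eps^{\chi+s-q}\,r^{2\chi-\gamma}.
\end{equation}

\subsection{A key lemma}

\begin{lemma}\label{lem:key}
Let $r\to\infty$. Let $\pi_1,\pi_2,\pi_3$ be patterns of scales $o(r)$, and let $x,y$ be sites such that $|x|$, $|y|$ and $|x-y|$ are of order $r$. All of these may depend on $r$. Then, with $Y_i=Y_{\pi_i}$ and $\kappa_i=\kappa_{\pi_i}$,
\[
\E\big[(\kappa_2Y_1(x)-\kappa_1Y_2(x))\,Y_3(y)\big]=o(r^{-q-\delta}).
\]
\end{lemma}

\begin{proof}
Say that an estimate holds \emph{locally} if it holds uniformly on $\{r/K\le t\le Kr\}$ for every $K$. We use the following principle four times.

\smallskip
($*$) \emph{Suppose that $|f|\le C(r/(1\vee t))^s$ everywhere, with $0<s<q$. Suppose that locally $k\ge(\Lambda(q)-o(1))t^{-\alpha}$ and $(\A-k)f=o(r^{-\alpha})$. Then $f\to0$ locally.}
\smallskip

To prove it, take $s'\in(s,q)$ and
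\[
\Psi=1+r^{s'}h_{s',1}(\cdot-x)+r^{s'}h_{s',1}(\cdot-y).
\]
Given $\eps>0$, we have $|f|\le\eps\Psi$ outside $\{r/K\le t\le Kr\}$ if $K$ and $r$ are large. Inside this set, $(\A-k)\Psi\le-k\le-c_Kr^{-\alpha}$ for large $r$, by Lemma \ref{lem:pow}. The maximum principle applied to $\pm f-\eps\Psi$ gives $|f|\le\eps\Psi$ everywhere, which proves ($*$).

For $i=1,2$, let $u_i,a_i,b_i,W_i$ be the functions attached to $(\pi_i,\pi_3)$ and $(x,y)$. Locally, $u_i$ is of order $r^{-\gamma}$ and at least $(\omega-o(1))t^{-\gamma}$. Also $a_i$ and $b_i$ are $O(r^{-q})$, $W_i=O(r^{-q-\delta})$, and $u_i^+\sim u_i$ because the scales are $o(r)$.

First apply ($*$) to $r^\gamma(u_1-u_2)$, with $s=\gamma$ and with $k$ the slope of $F$ between $u_1$ and $u_2$. We get $u_1\sim u_2$ locally. From now on let $k=F'(u_1)$. By \eqref{eq:F}, we may locally replace every dot in \eqref{eq:abW} by $u_1$, for both values of $i$, at the cost of factors $1+o(1)$.

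Second, Lemma \ref{lem:mom}(1) with $D=|x-y|/2$ gives
\begin{equation}\label{eq:defect}
0\le w_{\pi_3}(\cdot-y)-b_i\le Cr^{-\gamma}(1\vee t)^{-\delta},\qquad
0\le w_{\pi_i}(\cdot-x)-a_i\le Cr^{-\gamma}(1\vee t)^{-\delta}.
\end{equation}
So ($*$) applies to $r^q(b_1-b_2)$ with $s=\delta$, and $b_1-b_2=o(r^{-q})$ locally.

Third, let
\[
f_1=r^q(\kappa_2a_1-\kappa_1a_2),\qquad f_0=r^q(\kappa_2w_{\pi_1}-\kappa_1w_{\pi_2})(\cdot-x).
\]
Locally, $f_0\to0$ by Lemma \ref{lem:ratio}. Hence $(\A-k)f_0=o(r^{-\alpha})$ by \eqref{eq:uk}. Also $(\A-k)f_1=o(r^{-\alpha})$ by \eqref{eq:abW}. By \eqref{eq:defect}, ($*$) applies to $f_1-f_0$ with $s=\delta$. Thus $f_1\to0$ locally.

Finally, let $f=r^{q+\delta}(\kappa_2W_1-\kappa_1W_2)$. Lemma \ref{lem:mom}(3) gives $|f|\le C(r/(1\vee t))^\delta$. Locally, $F''(u_1)=O(r^{\gamma-\alpha})$, and the last two steps yield
\[
(\A-k)f=-r^{q+\delta}F''(u_1)(\kappa_2a_1b_1-\kappa_1a_2b_2)+o(r^{-\alpha})=o(r^{-\alpha}).
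\]
By ($*$), $f(0)\to0$, which is the claim.
\end{proof}

\subsection{The convergence}
Let $\pi_1,\pi_2$ have scales $o(r)$, and put $H(x)=\kappa_2Y_1(x)-\kappa_1Y_2(x)$. We claim that
\begin{equation}\label{eq:compare}
r^{-\chi}\sum_xH(x)\longrightarrow0\qquad\text{in $\Pn$-probability}.
\end{equation}
Expand $\E[(\sum_{\cC_K}H)^2]$. By Lemma \ref{lem:key}, the pairs with $|x-y|>\eps r$ contribute $o(r^{2d-q-\delta})=o(r^{2\chi-\gamma})$. For the other pairs, use
\[
H(x)H(y)\le C\big(Y_1(x)Y_1(y)+Y_2(x)Y_2(y)\big)
\]
and \eqref{eq:diag}. As $\eps$ is arbitrary, \eqref{eq:cost} shows that $r^{-\chi}\sum_{\cC_K}H\to0$ in $L^2(\Pn)$.

For the remaining sites, \eqref{eq:cost} and Lemma \ref{lem:mom}(1)--(2), with $U=1/n$, $D=r$ and $R=Kr$, give
\[
\E^{(n)}\Big[(1-e^{-\bT/n})\sum_{|x|\le r/K}Y_i(x)\Big]\le CK^{-\chi}r^\chi,\qquad
\E^{(n)}\Big[e^{-\bT/n}\sum_{|x|>Kr}Y_i(x)\Big]\le CK^{d-q-\alpha}r^\chi .
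\]
Both powers of $K$ are negative and $\bT/n$ is tight in $(0,\infty)$, so \eqref{eq:compare} follows. Together with \eqref{eq:wup}, these bounds also show that $r^{-\chi}\sum_xY_i(x)$ is tight.

Let $g(t)=e^{-t}-e^{-2t}$. For a finite measure $\nu$ on $\R^d$, set
\[
Z_\eps(\nu)=\frac{\eps^{-\delta}}{\kappa_*}\int_{\R^d}g\Big(\eps^{-\gamma-\alpha}\int\big(1-|y-z|/\eps\big)_+\,\nu(dy)\Big)\,dz .
\]
As $g$ is Lipschitz, $Z_\eps$ is weakly continuous, and Lipschitz for the total variation norm. If $\pi$ is the soft pattern of scale $\eps r$, then $\kappa_*^{-1}r^{-\chi}\sum_xY_\pi(x)$ is a Riemann sum for $Z_\eps(\mu_n)$, with error at most $C_\eps\mu_n(\R^d)/r$.

Now \eqref{eq:compare} holds with $\pi_1$ hard and $\pi_2$ soft of scale $\eps_nr$, for every sequence $\eps_n\to0$ such that $\eps_nr\to\infty$. By a diagonal argument and linearity, for every boundary observable $\varphi$ and every $\vartheta>0$,
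\begin{equation}\label{eq:approx}
\lim_{\eps\to0}\limsup_{n\to\infty}\Pn\big(|r^{-\chi}S_\varphi-\kappa(\varphi)Z_\eps(\mu_n)|>\vartheta\big)=0 .
\end{equation}

Let $\varphi_0(S)=1_{\{0\notin S,\ e_1\in S\}}$. From any starting point, exactly one of the sites $0$ and $e_1$ is visited with positive probability. By Theorem \ref{theo:1} and symmetry, $\kappa(\varphi_0)>0$. Thus \eqref{eq:approx} and \eqref{eq:mu} show that $Z_\eps(\mu)$ is Cauchy in probability as $\eps\to0$. We define
\[
Z=\lim_{\eps\to0}Z_\eps(\mu).
\]
Then \eqref{eq:approx} gives the joint convergence of the variables $r^{-\chi}S_{\varphi}$ to $\kappa(\varphi)Z$.

The argument is unchanged if the soft potentials are multiplied by a fixed constant, and it then produces the same $Z$. A dilation of $\mu$ amounts to such a multiplication and a change of $\eps$, so it only multiplies $\lim_\eps Z_\eps$ by a constant. This proves the last assertion of the theorem.

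The perimeter is $S_\varphi$ for $\varphi(S)=\sum_{i\le d}1_{\{\#(S\cap\{0,e_i\})=1\}}$, and $\kappa_\Per>0$ by Theorem \ref{theo:1}. If $d=1$, then $\Isl=\Per/2$. If $d\ge2$, let $\phi_m(S)=1/j$ when $0$ belongs to a component of $S$ with $j\le m$ sites, and $\phi_m(S)=0$ otherwise. This is a boundary observable, and $S_{\phi_m}$ counts the islands with at most $m$ sites. By the isoperimetric inequality,
\[
0\le\Isl-S_{\phi_m}\le Cm^{-(d-1)/d}\,\Per .
\]
Once we know that $Z>0$, this shows that the non-decreasing sequence $\kappa(\phi_m)$ has a finite limit $\kappa_\Isl$, and it gives the convergence of $\Isl$. Under (LR), a distant ancestor may jump to $0$ and die there without children, so $\kappa_\Isl\ge\kappa(\phi_1)>0$.

\subsection{Positivity of the limit}
It remains to prove that $Z>0$ a.s. Call $x$ a \emph{boundary site} of a process if the process visits $x+e_1$ but not $x$. The process $X$ has $S:=S_{\varphi_0}$ boundary sites. Let $S_\rho$ be the number of those within distance $\rho$ of $3\rho e_1$. For large $\rho$,
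\begin{equation}\label{eq:seed}
\Pb(S_\rho\ge c\rho^\chi)\ge c\rho^{-\gamma}.
\end{equation}
Indeed, $\E[S_\rho]\ge c_1\rho^{\chi-\gamma}$ by Theorem \ref{theo:1}, and $\E[S_\rho^2]\le C\rho^{2\chi-\gamma}$ by \eqref{eq:diag}. Let $E_0=\{\bT\le(\eps\rho)^{\gamma+\alpha}\}$. Lemma \ref{lem:mom}(2) and \eqref{eq:const} give
\[
\E[S_\rho;E_0]\le C\eps^\alpha\rho^{\chi-\gamma},\qquad \Pb(E_0^c)\le C(\eps\rho)^{-\gamma}.
\]
Choosing $\eps$ and then $c$ small, we get $\E[S_\rho;S_\rho\ge c\rho^\chi]\ge\frac12c_1\rho^{\chi-\gamma}$. The Cauchy--Schwarz inequality yields \eqref{eq:seed}.

\subsubsection{The case {\rm(LR)}}
Call a jump \emph{long} if its length exceeds $Kr$. Long jumps occur at a rate $\lambda$ of order $(Kr)^{-\alpha}$. The \emph{core} is the process obtained by removing each particle when it makes a long jump. Let $\bT'$ be its total lifetime and $J$ the number of removed particles.

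Given the genealogy and the lifetimes, the mean of $\bT-\bT'$ is at most $\lambda\bT$ times the extinction time, and $J-\lambda\bT'$ is centered with variance at most $\lambda\bT$. Since $\lambda n\to\infty$, the event $E=\{\bT'\ge n/2,\ J\ge\lambda n/4\}$ satisfies
\[
\lim_{K\to\infty}\liminf_{n\to\infty}\Pn(E)=1.
\]
This event depends only on the core. By \eqref{eq:cost} and \eqref{eq:const}, $\Pn(\,\cdot\,\cap E)\le C\,\Pb(\,\cdot\mid E)$, with $C$ independent of $K$.

Given the core, the $J$ long jumps are i.i.d., with atoms of mass at most $C(Kr)^{-d}$. The $J$ processes which follow them, seen from their starting points, are independent copies of $X$, independent of these jumps. By \eqref{eq:seed}, on $E$ one of them has at least $c(\eps r)^\chi$ boundary sites, except with probability $\exp(-cK^{-\alpha}\eps^{-\gamma})$.

Take the first such copy and condition on everything except its initial jump. Let $\bR'$ be the range of the rest of the process. A given boundary site of the copy falls in $\bR'$ with probability at most $C(Kr)^{-d}\#\bR'$, and otherwise it is a boundary site of $X$. By Markov's inequality, for any $M$,
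\[
\Pn\big(S<\tfrac c2(\eps r)^\chi\big)\le\Pn(\#\bR>Mr^d)+\Pn(E^c)+CMK^{-d}+Ce^{-cK^{-\alpha}\eps^{-\gamma}} .
\]
By Lemma \ref{lem:mom}(2), $r^{-d}\#\bR$ is tight under $\Pn$. Letting successively $n\to\infty$, $\eps\to0$, $K\to\infty$ and $M\to\infty$, we obtain $\Pb(Z=0)=0$.

\subsubsection{The case {\rm(SR)}}
Call the first coordinate of a site its \emph{level}. Let $\bM$ be the highest level visited, and let $R_0$ bound the length of the jumps. We have
\begin{equation}\label{eq:M}
\Pb(\bM\ge\rho)\le C\rho^{-\gamma}.
\end{equation}
Indeed, the level must then visit $[\rho,\rho+R_0]$, and the proof of Lemma \ref{lem:nonlin} also applies in dimension one.

We reveal $X$ step by step, starting with the ancestor frozen at $0$. At each step we pick a frozen particle of lowest level, say $j$, and run its progeny, freezing each particle as soon as its level exceeds $j$. After each step, all revealed sites have a level at most $R_0$ above that of the lowest frozen particle. The number $N_i$ of frozen particles after step $i$ is a non-negative supermartingale, by criticality. It decreases by at most one at each step and ends at $0$.

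Let $0<\eps_2<\eps_1$, $m_1=\lceil\eps_1r^\gamma\rceil$ and $m_2=\lceil\eps_2r^\gamma\rceil$. Let $\tau$ be the first step at which $N_i=m_2$ after having been at least $m_1$, and let $\mathcal G$ be the information revealed at that step. Then $\{\tau<\infty\}=\{\max N_i\ge m_1\}$, and this event has probability at most $1/m_1$. We need three facts.

\smallskip
(a) \emph{$\limsup_n\Pn(\tau=\infty)\to0$ as $\eps_1\to0$.} Apply the branching property at the first step after which all frozen particles have level at least $\rho$. By \eqref{eq:M},
\[
\Pb(\bM\ge2\rho,\ \max N_i<m_1)\le Cm_1\rho^{-2\gamma}.
\]
Hence $\Pn(\bM\ge2\vartheta r,\ \tau=\infty)\le C\eps_1\vartheta^{-2\gamma}$ for large $n$. Moreover, $r/\bM$ is tight under $\Pn$. Indeed, given the genealogy and the lifetimes, the ancestral path of the last particle is a copy of $L$ run for a time of order $r^2$.

(b) \emph{For fixed $\eps_1$, on $\{\tau<\infty\}$, the number of particles and the total lifetime left unrevealed, divided by $n$, tend to $0$ in $\Pn$-probability as $n\to\infty$ and then $\eps_2\to0$.} Given $\mathcal G$, these are sums of $m_2$ independent copies of $\bN$ or of $\bT$, hence of order $m_2^\beta\sim\eps_2^\beta n$. It suffices to note that $\Pn(\,\cdot\,;\tau<\infty)\le C\eps_1^{-1}\Pb(\,\cdot\mid\tau<\infty)$.

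(c) \emph{On $\{\tau<\infty\}$ and for large $n$, $\Pb(S\ge c_0m_2^{\chi/\gamma}\mid\mathcal G)\ge c_0$, with $c_0>0$ independent of $\eps_1$ and $\eps_2$.} Take $\rho=C_1m_2^{1/\gamma}$, with $C_1$ such that $m_2\Pb(\bM\ge\rho)\le1/2$. For each frozen particle, consider the event that its progeny, seen from its position, realizes the event in \eqref{eq:seed}, while no other frozen particle has a descendant which gains $\rho$ levels. These $m_2$ events are disjoint, and each has probability at least $c\rho^{-\gamma}/2$. On each of them, the boundary sites counted in \eqref{eq:seed} lie above the rest of the range, so $S\ge c\rho^\chi$.

\smallskip
Fix $\vartheta>0$. Let $\mu_n'$ be the part of $\mu_n$ revealed at step $\tau$, and let
\[
E=\{\tau<\infty,\ \text{at least $n$ particles are revealed by step $\tau$},\ Z_\eps(\mu_n')\le\vartheta\}.
\]
This event belongs to $\mathcal G$ and is contained in $\{\bN\ge n\}$. So (c) gives
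\begin{equation}\label{eq:01}
\Pn\big(E,\ S\ge c_0\eps_2^{\chi/\gamma}r^\chi\big)\ge c_0\Pn(E).
\end{equation}
Let successively $n\to\infty$, $\eps_2\to0$, $\eps_1\to0$ and $\eps\to0$, and write $S'=r^{-\chi}S/\kappa(\varphi_0)$. By (a), (b), \eqref{eq:approx} and $\mu(\R^d)>1$, we have
\[
\{S'<\vartheta/2\}\subset E\subset\{S'\le2\vartheta\}
\]
up to events whose probability vanishes in this limit. Since $S'$ converges in law to $Z$, \eqref{eq:01} yields $\Pb(0<Z\le2\vartheta)\ge c_0\Pb(Z=0)$. Letting $\vartheta\to0$ gives $\Pb(Z=0)=0$, and Theorem \ref{theo:2} is proved.\qed

\section{Proof of Theorem \ref{theo:3}}

In this section (LR) holds with $d=1$, so that $\alpha\le\gamma<1<\gamma+\alpha$.

\subsection{A covering lemma}

\begin{lemma}\label{lem:cover}
The function $v_m(z)=\Pb_z(\{0,\dots,m\}\subset\bR)$ is $2m$-positive, uniformly in $m\ge1$.
\end{lemma}

\begin{proof}
Let $b$ be a large integer. Let $I$ be an interval of $\rho$ sites, and let $I'\subset I$ be an interval of $\rho/b$ sites. Start one particle from $z$, freeze the particles when they enter $I'$, and let $N$ be the number frozen. With $\lambda=\rho^{-\gamma}$, the function $f(z)=\E_z[1-e^{-\lambda N}]$ is at most $\lambda$, since $\E_z[N]\le1$. Outside $I'$ it satisfies $\A f=F(f)\le C\rho^{-\alpha}f$.

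Let $\sigma$ be the entrance time of $L$ into $I'$. For $z\in I$, optional stopping and the strong Markov property give
\[
\frac{f(z)}{1-e^{-\lambda}}\ge\E_z\big[e^{-C\rho^{-\alpha}\sigma}\big]
\ge\frac{\int_0^\infty e^{-C\rho^{-\alpha}t}\,\Pb_z(L_t\in I')\,dt}{\max_y\int_0^\infty\Pb_y(L_t\in I')\,dt}
\ge\frac{c\,\rho^\alpha/b}{C(\rho/b)^\alpha}.
\]
The last step uses the local limit theorem and $\alpha<1$. Thus $f\ge2\xi\lambda$ on $I$, where $\xi=c\,b^{\alpha-1}$ and $c$ depends on neither $b$ nor $\rho$. If we start with at least $M$ particles in $I$, Markov's inequality gives $\Pb(N<\xi M)\le e^{-\xi\lambda M}$.

Since $\gamma+\alpha>1$, we may fix $b$ such that $\xi b^\gamma\ge2$. Say that an interval of $\rho$ sites has \emph{load} $\vartheta$ if it holds at least $\vartheta\rho^\gamma$ frozen particles. We have shown that if $I$ has load $\vartheta$ and its particles are released, then $I'$ receives load $2\vartheta$, except with probability $e^{-\xi\vartheta}$.

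Now let $I_*\supset\{0,\dots,m\}$ be an interval whose size is the least power of $b$ exceeding $m$. Let $I$ have the same center, up to rounding, and $\rho=b^j\#I_*$ sites. Given $K$, choose $j$, independently of $m$, so large that $B_{2Km}$ lies in the middle third of $I$. Start from a point of $B_{2Km}$.

By \eqref{eq:mu} and the tightness of the extinction time, with probability at least $c\rho^{-\gamma}$ the particles spend a total time at least $c\rho^{\gamma+\alpha}$ in $I$ and die out before time $C\rho^\alpha$. There is then a time at which $I$ holds at least $\vartheta_0\rho^\gamma$ particles, where $\vartheta_0>0$ does not depend on $j$ or $m$. Freeze these particles at the first such time.

Pass from $I$ to $I_*$ through $j$ nested intervals. By the branching property, $I_*$ receives load $2^j\vartheta_0$ with conditional probability at least
\[
\prod_{i\ge0}\big(1-e^{-\xi2^i\vartheta_0}\big)>0.
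\]
Finally, divide $I_*$ repeatedly into $b$ equal parts, down to single sites, and repeat the freezing along each nested chain. The probability that some step fails to double the load is at most
\[
\sum_{i\ge0}b^{i+1}e^{-\xi2^{i+j}\vartheta_0},
\]
which is less than $1/2$ if $j$ is large. If no step fails, every site of $I_*$ is visited. Hence $v_m\ge c_Km^{-\gamma}$ on $B_{2Km}$.
\end{proof}

\subsection{The length of the islands}
The number of islands with at least $j$ sites is $S_\varphi$, where $\varphi(S)=1_{\{-1\notin S,\ \{0,\dots,j-1\}\subset S\}}$. By Theorem \ref{theo:2}, $Q(j)$ exists and equals $\kappa(\varphi)/\kappa_\Isl$. Consider the boundary observables
\[
\psi_m(S)=1_{\{0\in S,\ \{0,\dots,m\}\not\subset S\}},\qquad \psi'_m(S)=1_{\{\#(S\cap\{0,m\})=1\}} .
\]
An island with $j$ sites contributes $j\wedge m$ to $S_{\psi_m}$. Also
\[
S_{\psi'_m}=2\,\#\{x\in\bR:\ x+m\notin\bR\}\le2S_{\psi_m}.
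\]
Hence, by Theorem \ref{theo:2},
\begin{equation}\label{eq:Q}
\tfrac12\kappa(\psi_m')\le\kappa(\psi_m)=\kappa_\Isl\sum_{j=1}^mQ(j).
\end{equation}

Take $\ell=2m$. The function $w(z)=\E_z[\psi_m(\bR)]=u_{\{0\}}(z)-v_m(z)$ is $\ell$-bounded, because $w\le Ch_{\gamma,1}$ and $\gamma<1$. A set is covered as soon as the progeny of one child covers it. So conditioning on the first jump or death gives $\A v_m\le F(v_m)$ outside $B_\ell$. By Lemmas \ref{lem:cover} and \ref{lem:nonlin}(1),
\[
\A w\ge F(u_{\{0\}})-F(v_m)\ge F'(v_m)\,w\ge k_-w\qquad\text{outside }B_\ell .
\]
Lemma \ref{lem:lin}(1) then gives $\kappa(\psi_m)\le Cm^\delta$.

Next, let $w'(z)=\E_z[\psi'_m(\bR)]$. This function is positive and at least $|u_{\{0\}}(z)-u_{\{0\}}(z-m)|$. As $u_{\{0\}}(z)\sim\omega|z|^{-\gamma}$, it is $\ell$-positive, uniformly in $m$. The function $u_{\{0,m\}}\le u_{\{0\}}+u_{\{m\}}$ is $\ell$-bounded. So \eqref{eq:super} and Lemma \ref{lem:nonlin}(2) give $\A w'\le k_+w'$ outside $B_\ell$. By Lemma \ref{lem:lin}(2), $\kappa(\psi'_m)\ge c\,m^\delta$.

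Together with \eqref{eq:Q}, these two bounds give
\[
c\,m^\delta\le\sum_{j=1}^mQ(j)\le C\,m^\delta .
\]
Since $Q$ is non-increasing, $Q(m)\le Cm^{\delta-1}$. For a large fixed integer $K$, we also have
\[
Km\,Q(m)\ge\sum_{m<j\le Km}Q(j)\ge(cK^\delta-C)m^\delta\ge m^\delta.
\]
As $\chi=1-\delta$, Theorem \ref{theo:3} follows.\qed

\begin{thebibliography}{99}

\bibitem{AW} R. Abraham and W. Werner. Avoiding-probabilities for Brownian snakes and super-Brownian motion. \emph{Electron. J. Probab.} 2 (1997).

\bibitem{Aur} A. Aurillard. Recurrence and capacity of stable branching random walks. arXiv:2608.30668.

\bibitem{CLR} X. Cao, P. Le Doussal and A. Rosso. Clusters in an epidemic model with long-range dispersal. \emph{Phys. Rev. Lett.} 129 (2022). arXiv:2203.14663.

\bibitem{CV} H. Chen and L. V\'eron. Weakly and strongly singular solutions of semilinear fractional elliptic equations. \emph{Asymptot. Anal.} 88 (2014).

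\bibitem{DLG} T. Duquesne and J.-F. Le Gall. Random trees, L\'evy processes and spatial branching processes. \emph{Ast\'erisque} 281 (2002).

\bibitem{Hong} J. Hong. On the boundary local time measure of super-Brownian motion. \emph{Electron. J. Probab.} 25 (2020).

\bibitem{HMP} J. Hong, L. Mytnik and E. Perkins. On the topological boundary of the range of super-Brownian motion. \emph{Ann. Probab.} 48 (2020).

\bibitem{HJRS} H. Hou, Y. Jiang, Y.-X. Ren and R. Song. Tail probability of maximal displacement in critical branching L\'evy process with stable branching. arXiv:2310.05323.

\bibitem{Kor} I. Kortchemski. A simple proof of Duquesne's theorem on contour processes of conditioned Galton--Watson trees. \emph{S\'eminaire de Probabilit\'es XLV}, Springer (2013).

\bibitem{LS1} S. P. Lalley and Y. Shao. On the maximal displacement of critical branching random walk. \emph{Probab. Theory Related Fields} 162 (2015).

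\bibitem{LS2} S. P. Lalley and Y. Shao. Maximal displacement of critical branching symmetric stable processes. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52 (2016).

\bibitem{LG} J.-F. Le Gall. The probability that a branching random walk does not hit a point. arXiv:2611.09503.

\bibitem{LGL} J.-F. Le Gall and S. Lin. The range of tree-indexed random walk in low dimensions. \emph{Ann. Probab.} 43 (2015).

\bibitem{MP} L. Mytnik and E. Perkins. The dimension of the boundary of super-Brownian motion. \emph{Probab. Theory Related Fields} 174 (2019).

\bibitem{Pro} C. Profeta. On the maximal displacement of some critical branching L\'evy processes with stable offspring distribution. arXiv:2503.18451.

\bibitem{SF} S. Sawyer and J. Fleischman. Maximum geographic range of a mutant allele considered as a subtype of a Brownian branching random field. \emph{Proc. Natl. Acad. Sci. USA} 76 (1979).

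\bibitem{Zhu} Q. Zhu. On the critical branching random walk III: the critical dimension. arXiv:1701.08917.

\end{thebibliography}

\end{document}
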